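# The range of the Chevalley restriction theorem for commuting schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Ngô conjectured that the invariant functions on the scheme of commuting $d$-tuples in a reductive Lie algebra restrict isomorphically to the Weyl group invariants on $\mathfrak t^d$. We decide this conjecture for every simple Lie algebra and every $d$, except for $E_6$ and $E_7$ with $d=3,4$. It holds for all $d$ only in types $A$ and $C$. For triples it holds in all classical types and fails for $G_2$, $F_4$ and $E_8$. The answer is the same in characteristic $p>p_0$, with $p_0$ independent of $d$.

## 1. Introduction

Let $G$ be a connected reductive group over $k=\mathbb C$, with Lie algebra $\mathfrak g$, Cartan subalgebra $\mathfrak t$, rank $r$ and Weyl group $W$. Let $\mathfrak C^d\subset\mathfrak g^d$ be the subscheme defined by $[x_i,x_j]=0$. In their study of the Hitchin morphism in dimension $d$, Chen and Ngô [CN1, Conjecture 3.1] conjectured that
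$$\mathrm{res}_d:\ A_d(\mathfrak g):=k[\mathfrak C^d]^G\longrightarrow k[\mathfrak t^d]^W$$
is always an isomorphism.

**Known results.** The conjecture holds for all $d$ in type $A$ (Vaccarino [V], Domokos [D]) and in type $C$ (Chen–Ngô [CN2]). It holds for all $\mathfrak g$ when $d=2$ (Li–Nadler–Yun [LNY]), and Sempliner–Yang [SY] recently showed that $\mathfrak C^2$ itself is normal and Cohen–Macaulay. Song–Xia–Xu [SXX] state the conjecture as a theorem for all orthogonal groups. Xia [X] states it for classical groups in characteristic $p$, for $p$ above a bound doubly exponential in $d$. We show that both statements fail for orthogonal groups.

Setting $x_{d+1}=0$ makes $\mathrm{res}_d$ a retract of $\mathrm{res}_{d+1}$. So there is a threshold $\delta(\mathfrak g)\le\infty$ such that $\mathrm{res}_d$ is an isomorphism exactly when $d\le\delta(\mathfrak g)$. It is the minimum of the thresholds of the simple factors.

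**Theorem A.** *The thresholds are as follows.*

| $\mathfrak g$ | $A_r,\ C_r$ | $B_r\ (r\ge3)$ | $D_4,D_5,D_6$ | $D_r\ (r\ge7)$ | $G_2,F_4,E_8$ |
|---|---|---|---|---|---|
| $\delta(\mathfrak g)$ | $\infty$ | $3$ | $4$ | $3$ | $2$ |

*In these types $A_d(\mathfrak g)$ is non-reduced for every $d>\delta(\mathfrak g)$. For $E_6$ and $E_7$ it is non-reduced for $d\ge5$, so $2\le\delta\le4$.*

**Theorem B.** *Let $G$ be a split connected reductive group over $\mathbb Z$. There is a number $p_0$, depending only on $G$, such that for every algebraically closed field $K$ of characteristic $p>p_0$ and every $d$:*

1. *$K[\mathfrak C^d]$ has a good filtration, and $K[\mathfrak C^d]^G$ has the same Hilbert series as in characteristic zero;*
2. *$\mathrm{res}_d$ is an isomorphism over $K$ if and only if $d\le\delta(\mathfrak g)$.*

**Corollary C.** *Whenever $A_d(\mathfrak g)$ is non-reduced, so is the character scheme $\operatorname{Hom}(\mathbb Z^d,G)/\!/G$. In particular, the character scheme of the 3-torus is non-reduced for $G_2$, $F_4$ and $E_8$.*

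The universal spectral data morphism of [CN1, Conjecture 3.2] does not exist in these cases, since its existence implies reducedness. We do not settle $E_6$ and $E_7$ for $d=3,4$, and our $p_0$ is not explicit.

**Relation to other work.** Our starting point was the analogue with two odd variables, due to Cachazo–Douglas–Seiberg–Witten; see [W, EK, CF]. There the quadratic invariant $S$ satisfies $S^j\ne0$ for $j$ below the dual Coxeter number. Under Schur–Weyl duality, $S^j$ corresponds to a $j\times j$ Gram determinant. Thus failure for $d>r$ outside types $A$ and $C$, including the case of $G_2$, is implicit in that literature. Failure of a super version for $\mathfrak{so}_7$ was found in [CL, Ch]; see also [LLC]. We use none of these results.

Gram determinants do not detect the failures for $F_4$ and $E_8$ at $d=3$, or for $D_r$ at $d=4$. These failures, the proofs of the positive orthogonal cases, and Theorem B are the main new results.

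The step of [SXX] that fails is the degree bound in its Lemma 3.3. In the notation of §3, it says that $\pi_N(e_n(b))=0$ for $n>r$. The orthogonal case of [X, Theorem 1.2(2)] depends on it.

## 2. Two reductions

By a theorem of Hunziker (see [CN1, §3]), $\mathrm{res}_d$ induces a homeomorphism of spectra. Its kernel is therefore the nilradical of $A_d$.

**Lemma 1.** *If $A_d(\mathfrak g)$ is reduced and $\mathfrak l=\operatorname{Lie}L$ is a Levi subalgebra, then $A_d(\mathfrak l)$ is reduced.*

*Proof.* Let $\mathfrak l^\circ\subset\mathfrak l$ be the locus where $\Delta(x)=\det(\operatorname{ad}x\mid\mathfrak g/\mathfrak l)$ is nonzero. The map $\mathfrak l^\circ/\!/L\to\mathfrak g/\!/G$ is étale. The map
$$G\times^L\mathfrak l^\circ\longrightarrow\mathfrak g\times_{\mathfrak g/\!/G}(\mathfrak l^\circ/\!/L)$$
is étale, and bijective by Jordan decomposition, so it is an isomorphism.

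Pull it back along $x_1:\mathfrak C^d\to\mathfrak g$. For $x_1\in\mathfrak l^\circ$, the equation $[x_1,x_i]=0$ forces $x_i\in\mathfrak l$ scheme-theoretically. Taking invariants shows that $A_d(\mathfrak l)[\Delta(x_1)^{-1}]$ is étale over $A_d(\mathfrak g)$, hence reduced. Translating $x_1$ by the centre of $\mathfrak l$, we cover $\operatorname{Spec}A_d(\mathfrak l)$ by copies of this open set. ∎

*Proof of Corollary C.* Let $\mathfrak m$ be the ideal of the trivial representation in $\operatorname{Hom}(\mathbb Z^d,G)$. The exponential map identifies the completion at $\mathfrak m$, equivariantly, with the completion of $\mathfrak C^d$ at $0$. The filtrations $(\mathfrak m^n)^G$ and $(\mathfrak m^G)^n$ are cofinal, because $\bigoplus_n(\mathfrak m^n)^G$ is finitely generated. So the completed local ring of the character scheme is the completion of the graded ring $A_d$, which contains $A_d$. A reduced algebra of finite type has reduced completions. ∎

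## 3. Orthogonal Lie algebras

Let $\mathfrak g=\mathfrak{so}_N$ with $N\ge3$, so that $r=\lfloor N/2\rfloor$. In the ring of polynomials on $k^d$, let $P^-$ be the space of odd polynomials and $B$ the space of even polynomials without constant term. Let $B_2\subset B$ be the quadratic forms.

Let $\Lambda$ be the free commutative algebra on symbols $\mathsf p(b)$, linear in $b\in B$, graded by the degree of $b$. It is a ring of multisymmetric functions of points $v_1,v_2,\ldots\in k^d$, with $\mathsf p(b)=\sum_i b(v_i)$. Put
$$D(1+b)=\prod_i(1+b(v_i))=\exp\mathsf p(\log(1+b)),\qquad D(1+tb)=\sum_n e_n(b)t^n .$$
Define linear maps $m_n:\operatorname{Sym}^nB\to\Lambda$ by $m_n(b^{\odot n})=e_n(b)$, where $\odot$ is the product in $\operatorname{Sym}B$. The basis of monomial symmetric functions shows that each $m_n$ is injective and that $\Lambda=\bigoplus_n\operatorname{im}m_n$.

Setting $v_i=0$ for $i>r$ maps $\Lambda$ onto $k[\mathfrak t^d]^{W(B_r)}$, with kernel
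$$J=\bigoplus_{n>r}\operatorname{im}m_n .$$
This ideal is generated by $\operatorname{im}m_{r+1}$, since $\mathsf p(b)e_n(b)-(n+1)e_{n+1}(b)\in\operatorname{im}m_n$.

We use Weyl's two fundamental theorems for the orthogonal group [We]. By the first, $O_N$-invariants of matrices are generated by traces of words. Hence
$$\pi_N:\Lambda\to k[\mathfrak C^d]^{O_N},\qquad\mathsf p(b)\mapsto\tfrac12\operatorname{tr}b(X_1,\dots,X_d),$$
is surjective. Put $\Sigma=\{ab-c^2: a,b,c\in P^-\}\subset B$.

**Lemma 2.** *The ideal $\ker\pi_N$ is generated by the coefficients*
$$R(s,\phi)=[t^{N+1}]\,D\big((1+ts)^2+t^2\phi\big),\qquad s\in B,\ \phi\in\Sigma .$$

*Proof.* Let $M\ge N$. In the exterior algebra on $\theta_i,\bar\theta_i$ ($1\le i\le M$), let $\langle\eta\rangle$ be the top coefficient of $\eta\exp(\theta^T\bar\theta)$, normalized by $\langle1\rangle=1$. Evaluate $a,b,c,s$ on commuting skew $M\times M$ matrices over any $k$-algebra, and put
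$$\omega=\tfrac12\theta^Ta\theta+\theta^T(s+c)\bar\theta+\tfrac12\bar\theta^Tb\bar\theta .$$
Then $\langle\exp t\omega\rangle$ is the normalized Pfaffian of
$$\begin{pmatrix}ta&1+ts+tc\\-1-ts+tc&tb\end{pmatrix}.$$
The blocks commute, so its square is $\det((1+ts)^2+t^2(ab-c^2))$. Square roots with constant term $1$ are unique, so
$$\langle\exp t\omega\rangle=\pi_MD\big((1+ts)^2+t^2(ab-c^2)\big).\tag{1}$$
For $M=N$ we have $\omega^{N+1}=0$. Hence $R(s,\phi)\in\ker\pi_N$.

Conversely, let $f\in\ker\pi_N$ be homogeneous. Take $M$ so large that $\pi_M$ is injective in this degree; restriction to the Cartan subalgebra shows that this is possible. Write $f$ as a polynomial $\tilde f$ in traces of nonempty words. On $\mathfrak{so}_N^d$ it lies in the commutator ideal. By averaging and the first fundamental theorem, it agrees there with a trace polynomial $f'$ in which every term contains some $[X_i,X_j]$. So the invariant $\tilde f-f'$ on $\mathfrak{so}_M^d$ vanishes on $\mathfrak{so}_N^d$, and equals $\pi_M(f)$ on the commuting scheme.

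By the second fundamental theorem, $\tilde f-f'$ is a linear combination of complete contractions of the following kind. Some $2(N+1)$ matrix indices are contracted with
$$\det(\delta_{i_\mu j_\nu})_{\mu,\nu=1}^{N+1}=\pm\langle\theta_{i_1}\cdots\theta_{i_{N+1}}\bar\theta_{j_1}\cdots\bar\theta_{j_{N+1}}\rangle,$$
and the remaining indices are contracted in pairs. The pair contractions assemble the matrices into traces and $N+1$ nonempty words.

On the commuting scheme, odd words are skew and even words are symmetric. So each contraction is a product of traces times $\langle\omega_1\cdots\omega_{N+1}\rangle$, with each $\omega_i$ of the form above. By polarization and (1), the last factor lies in the span of the $\pi_MR(s,\phi)$. The span of the $R(s,\phi)$ is graded, so $f$ lies in the ideal they generate. ∎

**Proposition 3.** *Put $\epsilon=2r+2-N\in\{1,2\}$. Let $Z$ be the space of homogeneous polynomials of degree $r+1$ on $B_2$ that vanish to order at least $\epsilon$ at every quadratic form of rank at most $3$. Then the degree $2r+2$ part of $\ker\mathrm{res}_d$ is dual to $Z$. Moreover, $\mathrm{res}_d$ is an isomorphism if and only if $Z=0$.*

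*Proof.* First consider $O_N$-invariants. There restriction is surjective, with kernel $J/\ker\pi_N$.

Split $R(s,\phi)$ into its parts of degree $j$ in $s$ and $l$ in $\phi$, where $j+2l=N+1$. By scaling $s$, each part lies in $\ker\pi_N$. Its terms have degree at least $2j+2l=N+1+j$ in $\Lambda$. The least value of $j$ is $\epsilon-1$, and these parts span $m_{r+1}(Y)$, where
$$Y=\operatorname{span}\{s^{\odot(\epsilon-1)}\odot\phi^{\odot(r+2-\epsilon)}: s\in B,\ \phi\in\Sigma\}\subset\operatorname{Sym}^{r+1}B .$$
All other parts have degree at least $2r+4$. So in degree $2r+2$ the kernel of restriction is $\operatorname{Sym}^{r+1}B_2/Y_{2r+2}$. The quadratic parts of elements of $\Sigma$ are exactly the forms of rank at most $3$. Hence this quotient is dual to $Z$.

Suppose $Z=0$. We show that $Y=\operatorname{Sym}^{r+1}B$, which gives $\ker\pi_N=J$. Let $\mathfrak v$ be the Lie algebra of vector fields on $k^d$ whose coefficients are odd polynomials without linear term. It acts on $\operatorname{Sym}^{r+1}B$ and raises degrees. It preserves $Y$, since for $v\in\mathfrak v$ the curve $(a+tva)(b+tvb)-(c+tvc)^2$ lies in $\Sigma$.

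If $b\in B$ has nondegenerate quadratic part, then $\mathfrak vb=B_{\ge4}$ modulo terms of arbitrarily high degree. This is the infinitesimal Morse lemma. Hence a polynomial in finitely many coordinates on $B$ that is killed by $\mathfrak v$ depends only on the quadratic part. Dually,
$$\operatorname{Sym}^{r+1}B=\operatorname{Sym}^{r+1}B_2+\mathfrak v\cdot\operatorname{Sym}^{r+1}B .$$
Since $Y\supset\operatorname{Sym}^{r+1}B_2$, induction on the degree gives $Y=\operatorname{Sym}^{r+1}B$.

For odd $N$, the $O_N$-invariants and $SO_N$-invariants coincide. For $N=2r$ there remains the space $A^-$ of functions transforming by $\det$. By the first fundamental theorem for $SO_N$, it is generated over the $O_N$-invariants by the Pfaffians $\operatorname{Pf}(a(X))$, $a\in P^-$. The identity
$$\operatorname{Pf}\big((1+ts)a(1+ts)\big)=\det(1+ts)\operatorname{Pf}(a)$$
shows that their linear span is stable under multiplication by $\operatorname{tr}s$. So $\operatorname{Sym}^rP^-\to A^-$ is surjective. Its composite with restriction is, up to a constant, $a^{\odot r}\mapsto\prod_{i\le r}a(v_i)$. This is an isomorphism onto the corresponding summand of $k[\mathfrak t^d]^W$. Thus restriction is always bijective on this summand. ∎

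We can now read off the thresholds.

- If $d\le3$, every form has rank at most $3$, so $Z=0$.
- If $d=4$, then $Z$ consists of the multiples of $\det^\epsilon$. It is nonzero exactly when $r+1\ge4\epsilon$, that is, for $B_r$ with $r\ge3$ and for $D_r$ with $r\ge7$.
- If $d=5$, the determinant vanishes to order $2$ in rank $3$. So $Z\ne0$ for $D_r$ with $r\ge4$.

This proves Theorem A in types $B$ and $D$. For example, for $\mathfrak{so}_7$ and $d=4$ the lowest nilpotent is $\det(\operatorname{tr}X_iX_j)$, which spans the $SL_4$-invariants of $J$ in degree $8$.

Since $E_6$ and $E_7$ have Levi subalgebras of type $D_4$, Lemma 1 gives the assertion for these two types.

## 4. Traces attached to distinguished nilpotent elements

Let $G$ be simple and adjoint, with Killing form $\langle\,,\rangle$. We construct linear functionals on $A_3$ as leading terms of traces of differential operators. The construction was suggested by the residue calculus of Heckman–Opdam [HO]. The functions $\gamma_e$ below are familiar from formal degrees; see [CO].

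Let $\xi_i$ be an orthonormal basis of $\mathfrak g$, with coordinates $x_i$ and derivatives $\partial_i$. Let $\mathcal D=D(\mathfrak g)$ be the Weyl algebra and $E=\sum x_i\partial_i+\frac12\dim\mathfrak g$. *Weight* means eigenvalue of $\operatorname{ad}E$. Let $\mu:\mathfrak g\to\mathcal D$ be the action of $\mathfrak g$ on $k[\mathfrak g]$. Antisymmetry of the structure constants gives
$$\sum x_i\mu(\xi_i)=\sum\partial_i\mu(\xi_i)=0.\tag{2}$$
Let $\mathcal B$ be the weight zero part of $(\mathcal D\otimes k[G])^G$, with $G$ acting on itself by conjugation. Let $\mathcal B_n$ be the subspace of order at most $n$, with $\mathcal B_{-1}=0$.

### The construction

Let $e$ be a distinguished nilpotent element and $2h$ the semisimple element of an $\mathfrak{sl}_2$-triple containing it. Then $\operatorname{ad}h$ defines a $\mathbb Z$-grading $\mathfrak g=\bigoplus\mathfrak g_j$ with $\dim\mathfrak g_0=\dim\mathfrak g_1$. If $L$ is the centralizer of $h$, the orbit map $L\to\mathfrak g_1$, $l\mapsto l\cdot e$, is étale. So $k[L]$ is a $D(\mathfrak g_1)$-module.

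Put $\mathfrak g'=\bigoplus_{j\ne1}\mathfrak g_j$. Let $F$ be the $D(\mathfrak g')$-module
$$F=k[\mathfrak g_{\le0}]\otimes\{\text{distributions supported at }0\in\mathfrak g_{\ge2}\}.$$
Then $M=k[L]\otimes F$ is a $\mathcal D$-module, and through $\mu$ it is a $(\mathfrak g,L)$-module. For a finite-dimensional $G$-module $V$, consider the relative Lie algebra cochain complex
$$C(V)=\big(\Lambda^\bullet(\mathfrak g/\mathfrak g_0)^*\otimes M\otimes V\big)^L\ \cong\ \Lambda^\bullet(\mathfrak g/\mathfrak g_0)^*\otimes F\otimes V .$$
The isomorphism is evaluation at $1\in L$. Elements of $(\mathcal D\otimes\operatorname{Hom}(V,V'))^G$ induce chain maps $C(V)\to C(V')$.

The operator $E'=E+\mu(h)$ lies in $D(\mathfrak g')$. It gives the generators of $F$ coming from $\mathfrak g_j$ the positive degree $|1-j|$. On $C(V)$, the operator $E$ acts as $E'$ on $F$ plus $h$ on the other two factors. So its eigenspaces are finite-dimensional and its eigenvalues are bounded below. For $a\in(\mathcal D\otimes\operatorname{End}V)^G$ of weight zero, define the supertrace
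$$\tau_e(a)=\pm\operatorname{str}\big(a\,q^E\mid C(V)\big).$$
The sign depends only on $e$ and is fixed in Lemma 4(b).

We make this explicit. For $a_1\in D(\mathfrak g_1)$, the functional $\psi\mapsto(a_1\psi)(1)$ on $k[L]$ is a distribution $\eta$ supported at $1$, of order at most $\operatorname{ord}a_1$. Invariants in $k[L]\otimes U$ are the maps $l\mapsto lu$. So a term $a_1\otimes a'\otimes a_V$ of $a$ contributes
$$\pm\,\eta_l\Big[\det\big(1-g\mid(\mathfrak g/\mathfrak g_0)^*\big)\ \operatorname{Tr}_F(a'\,l\,q^{E'})\ \operatorname{tr}_V(a_Vg)\Big],\qquad g=lq^h.\tag{3}$$
Thus $\tau_e(a)$ depends only on the function $g\mapsto\operatorname{tr}_V(ag)$. By the Peter–Weyl theorem, $\tau_e$ is a functional on $\mathcal B$.

Let $2s+1$ run over the dimensions of the irreducible $\mathfrak{sl}_2$-summands of $\mathfrak g$, with multiplicity. Put
$$\gamma_e(q)=\prod_s\frac{[s]}{[s+1]},\qquad[n]=\frac{q^{n/2}-q^{-n/2}}{q^{1/2}-q^{-1/2}} .$$

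**Lemma 4.**

(a) *For $f\in\mathcal B$, the series $\tau_e(f)$ is rational in $q^{1/2}$. If $f\in\mathcal B_n$ vanishes to order $m$ at $1\in G$, then $\tau_e(f)=O((q-1)^{m-n})$.*

(b) *For $\phi\in k[G]^G$, we have $\tau_e(E^n\phi)=(q\,d/dq)^n\big(\phi(q^h)\gamma_e(q)\big)$.*

(c) *Let $\sum b_i\otimes\xi_i\in(\mathcal D\otimes k[G]\otimes\mathfrak g)^G$ and $f\in(\mathcal D\otimes k[G])^G$. Let $X$ stand for either $x$ or $\partial$. Whenever the arguments have weight zero,*
$$\tau_e\Big(\sum\langle g\xi_i,\xi_j\rangle X_ib_j\Big)=q^{\pm1}\,\tau_e\Big(\sum b_iX_i\Big),\tag{4}$$
$$\tau_e\Big(\sum b_i\mu(\xi_i)+\xi_ib_i\Big)=0,\tag{5}$$
$$\tau_e\Big(\sum(\xi_if)X_i\Big)=0.\tag{6}$$
*Here $\xi_i$ differentiates functions on $G$ along $g\mapsto\exp(t\xi_i)g$.*

*Proof.* We have
$$\operatorname{Tr}_F(l\,q^{E'})=\pm\,q^{\dim\mathfrak g/2}\big/\det(1-qg\mid\mathfrak g'^*).$$
By Wick's formula, inserting $a'$ multiplies this by a polynomial of degree at most $\operatorname{ord}a'$ in the entries of $(1-qg)^{-1}$. This gives rationality.

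Substitute $q=\exp t$ and $l=\exp(tv)$, with $v\in\mathfrak g_0$. Since $\dim\mathfrak g/\mathfrak g_0=\dim\mathfrak g'$, the ratio of the two determinants lies in $k[[t,v]]$. Each entry of $(1-qg)^{-1}$ and each derivative in $\eta$ costs one factor $t^{-1}$. A function vanishing to order $m$ contributes $t^m$. This proves (a).

For $a_1=a'=1$, the ratio of determinants telescopes on each $\mathfrak{sl}_2$-summand, and (3) gives $\pm\phi(q^h)\gamma_e(q)$. We choose the sign to be $+$. Differentiating gives (b).

Equation (4) is cyclicity of the trace, applied to $X:V\to\mathfrak g\otimes V$ and $b:\mathfrak g\otimes V\to V$.

The operator $\sum b_i(\mu(\xi_i)+\xi_i)$ on $Y=M\otimes V$ factors through the map $Y\to\mathfrak g\otimes Y$, $y\mapsto\sum\xi_i\otimes\xi_iy$. This map is natural in the $(\mathfrak g,L)$-module $Y$ and is zero on $H^0(\mathfrak g,L;Y)$. By the universal property of derived functors, it is zero on all cohomology groups. This proves (5). Taking $b_i=fX_i$ and using (2) gives (6). ∎

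### Leading terms

Write $g=\exp z$, and let $y_i$ be the symbol of $\partial_i$. The principal symbol of an element of $\mathcal B_n$ then has components in the spaces $R_{n,n,m}$, where $R=k[\mathfrak g^3]^G$ is graded by the degrees in $x,y,z$. Finitely many components can be prescribed arbitrarily. The group $SL_3$ acts on $R$ and $A_3$ by mixing $x,y,z$.

**Proposition 5.** *Each $\tau_e(f)$, $f\in\mathcal B$, is regular at $q=1$. Let $\tau=\sum_e\lambda_e\,\tau_e|_{q=1}$ with $\lambda_e\in k$, and suppose that $\tau(\mathcal B_{n-1})=0$. Then there is an $SL_3$-invariant functional $u$ on $A_3$, of degree $(n,n,n)$, such that*
$$\tau(f)=u\big(\text{the }R_{n,n,n}\text{-component of the symbol of }f\big),\qquad f\in\mathcal B_n .$$
*In particular, $\tau$ vanishes on $\mathcal B_n\cap\mathcal D^G$ if $n>0$. If $n=2j$, then*
$$u\big(\langle x,y\rangle^{2j}\langle z,z\rangle^j\big)=(2j)!\sum_e\lambda_e\gamma_e(1)\langle h_e,h_e\rangle^j.\tag{7}$$

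*Proof.* By $\mathfrak{sl}_2$-theory, the polarization operator
$$x\partial_z:R_{n-1,n,m+1}\to R_{n,n,m}\tag{8}$$
is surjective for $m<n$. So by subtracting expressions of the form in (6), we can make the symbol of any $f\in\mathcal B_n$ vanish to order $n$ at $z=0$. Modulo $\mathcal B_{n-1}$, the element itself then vanishes to order $n$. Regularity follows from Lemma 4(a) by induction on $n$.

If $\tau(\mathcal B_{n-1})=0$, then $\tau$ on $\mathcal B_n$ depends only on the symbol. By Lemma 4(a), it is a sum of functionals $u_m$ on $R_{n,n,m}$ with $m\le n$.

By (4) and (5), it kills the invariants in the ideal generated by $gx-x$, $gy-y$ and $[x,y]$. Near $z=0$ this is the ideal of $\mathfrak C^3$, which is homogeneous. So each $u_m$ descends to $A_3$.

Modulo this ideal, the vector fields in (6) are $x\partial_z$ and $y\partial_z$. Hence each $u_m$ kills their images. By (8), $u_m=0$ for $m<n$. Finally, $u=u_n$ has weight zero for $\mathfrak{sl}_3$ and is killed by $x\partial_z$ and $y\partial_z$. It is therefore invariant under two copies of $\mathfrak{sl}_2$ that generate $\mathfrak{sl}_3$.

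For (7), apply Lemma 4(b) to $E^{2j}\phi^j$, where $\phi$ is a class function with $\phi(\exp z)=\langle z,z\rangle+\cdots$. ∎

### Restriction to the Cartan subalgebra

The Harish-Chandra homomorphism $\mathrm{HC}:\mathcal D^G\to D(\mathfrak t)^W$ is surjective, with kernel $(\mathcal D\mu(\mathfrak g))^G$ [LS]. It sends $E$ to the Euler operator plus $r/2$. On symbols it is the restriction $k[\mathfrak g^2]^G\to k[\mathfrak t^2]^W$, which is surjective by [LNY]. So every weight zero element of $D(\mathfrak t)^W$ has a weight zero lift of the same order.

Call $w\in W$ *elliptic* if it has no eigenvalue $1$ on $\mathfrak t$.

**Lemma 6.** *There is a virtual character $\sigma_e$ of $W$, supported on elliptic elements, such that for $a\in\mathcal D^G$ of weight zero,*
$$\tau_e(a)=\frac{q^{r/2}}{|W|}\sum_{w\in W}\sigma_e(w)\sum_{n\ge0}q^n\operatorname{tr}\big(\mathrm{HC}(a)\,w\mid k[\mathfrak t]_n\big).\tag{9}$$
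*If $\mathrm{HC}(a)$ preserves the symmetric algebra of the root lattice, this series has integer coefficients.*

*Proof.* By the proof of (5), each cohomology group $H$ of $C(k)$ is a $D(\mathfrak t)^W$-module. The operator $E$ is diagonalizable on $H$, with finite multiplicities and spectrum bounded below. The same holds for $H'=D(\mathfrak t)\otimes_{D(\mathfrak t)^W}H$, since $D(\mathfrak t)$ is finite over its invariants. So constant vector fields act locally nilpotently on $H'$. Hence $H'=k[\mathfrak t]\otimes U$ for a finite-dimensional $W$-module $U$, and $H=(k[\mathfrak t]\otimes U)^W$. This gives (9). Integrality follows because representations of $W$ are defined over $\mathbb Z$.

For $\alpha\in\mathfrak t^*$ and $v\in\mathfrak t$, the operator $\sum_mt^m\alpha^m\partial_v^m/m!$ is the algebra endomorphism induced by $1+t\,\alpha\otimes v$. The determinant formula for a rank one perturbation therefore gives
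$$\sum_nq^n\operatorname{tr}\Big(\frac{\alpha^m\partial_v^m}{m!}\,w\ \Big|\ k[\mathfrak t]_n\Big)=\frac{\nu_w^m}{\det(1-qw)},\qquad\nu_w=\big(v,\ qw(1-qw)^{-1}\alpha\big).\tag{10}$$
Averaging the operator over $W$ does not change the right side of (9). So by Proposition 5,
$$\sum_w\sigma_e(w)\,\nu_w^m\big/\det(1-qw)$$
is regular at $q=1$ for every $m$.

For generic $\alpha,v$ the rational functions $\nu_w$ are distinct, and $\nu_w$ has a pole at $1$ whenever $w$ is not elliptic. Inverting a Vandermonde matrix shows that each summand has a pole of order bounded independently of $m$. Hence $\sigma_e(w)=0$ for non-elliptic $w$. ∎

## 5. Commuting triples in $G_2$, $F_4$ and $E_8$

Assume, for a contradiction, that $\mathrm{res}_3$ is injective.

### Type $G_2$

Since $r=2$, the ring $k[\mathfrak t^3]$ has no $SL_3$-invariants of positive degree. There are two distinguished orbits, and they have different values of $\langle h,h\rangle$. Choose nonzero $\lambda_e$ with $\sum\lambda_e\gamma_e(1)=0$. Then $u=0$ in Proposition 5 for $n=0,1,2$ in turn. This contradicts (7) with $j=1$.

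### Types $F_4$ and $E_8$

Put $p=3$ for $F_4$ and $p=5$ for $E_8$, so that $r=2(p-1)$. Let $\Gamma$ be the Gram determinant of $x,y,z$.

**Lemma 7.** *For $n\le p$, the $W\times SL_3$-invariants of degree $(n,n,n)$ in $k[\mathfrak t^3]$ are zero if $n$ is odd, and are spanned by $\Gamma^{n/2}$ if $n$ is even.*

*Proof.* The odd case follows from $-1\in W$. The case $n=2$ follows from the irreducibility of $\Lambda^3\mathfrak t$. It remains to treat $E_8$ with $n=4$.

By skew Howe duality, the $SL_3$-invariants of this degree form the module $\Lambda^{12}(\mathfrak t\otimes k^4)^{SL_4}$. We have
$$\Lambda(\mathfrak t\otimes k^4)^{W(D_8)}=\operatorname{Sym}^8(\Lambda^{\rm even}k^4)\oplus\Lambda^8(\Lambda^{\rm odd}k^4).$$
The second summand has degree $16$. The degree $12$ part of the first is $\bigoplus_{i=0}^3\operatorname{Sym}^{2i}(\Lambda^2k^4)$. So the space of $W(D_8)\times SL_3$-invariants has dimension $4$.

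In Plücker coordinates $\pi_I$, it contains
$$F_j=\sum_{|J|=j}\Big(\sum_{I\supset J}\pi_I^2\Big)^2,\qquad0\le j\le3,$$
with $F_0$ proportional to $\Gamma^2$. On a real subspace with orthogonal projector $\Pi$, we have $\sum_jt^jF_j/F_0=\sum_Jt^{|J|}(\det\Pi_{J,J})^2$. This polynomial is multiplicative for sums of subspaces with disjoint supports.

Use the standard basis $e_1,\dots,e_8$, and let $A_n$ be the span of the $e_i-e_j$ with $i,j\le n+1$. The following pairs of subspaces are $W$-conjugate.

| Pair of subspaces | Difference of the polynomials, up to a scalar |
|---|---|
| $\langle e_1,e_2,e_3\rangle$ and $A_3$ | $t(1+t)^2$ |
| $\langle e_1,e_2,e_3+e_4\rangle$ and $\langle e_1+e_2,e_3+e_4,e_5+e_6\rangle$ | $t(2+t)(4+3t)$ |
| $A_2\oplus\langle e_4\rangle$ and $A_2\oplus\langle e_5+\dots+e_8\rangle$ | $t(1+t)(3+t)$ |

Indeed, $W(E_8)$ is transitive on subsystems of type $A_3$ and on those of type $3A_1$, and $W(E_6)$ is transitive on the vectors of norm $4$ in its root lattice. The three differences are linearly independent. So the $F_j$ form a basis, and only multiples of $F_0$ are $W$-invariant. ∎

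We use the distinguished orbits below. The numbers $2s+1$ are the Jordan block sizes of $\operatorname{ad}e$ in characteristic zero [La], and exponents in the column $s$ denote multiplicities. The number $I_e$ is $\langle h,h\rangle=\sum s(s+1)(2s+1)/3$, divided by $108$ for $F_4$ and by $1200$ for $E_8$. The last column is explained after (12).

| Orbit | $s$ | $I_e$ | $\ell_e$ | $\rho_e$ |
|---|---|---|---|---|
| $F_4(a_3)$ | $1^6,2^4,3^2$ | 1 | $1$ | $64$ |
| $F_4(a_2)$ | $1^3,2,3,4,5^2$ | 3 | $-2$ | $-4/5$ |
| $F_4(a_1)$ | $1,2,3,5^2,7$ | 5 | $1$ | $-32/175$ |
| $E_8(a_7)$ | $1^{10},2^{10},3^{10},4^6,5^4$ | 1 | $40$ | $331776$ |
| $E_8(a_6)$ | $1^3,2,3^5,4^3,5^3,6^3,7^3,8,9^2$ | 3 | $-135$ | $-4096/729$ |
| $E_8(b_5)$ | $1^4,2,3^2,4^3,5^3,7^3,8^3,9^2,11$ | 4 | $96$ | $-15552/3773$ |
| $E_8(a_1)$ | $1,5,7,9,11,13,14,17,19,23$ | 19 | $-1$ | $-55296/7436429$ |

In each type, $\sum\ell_eI_e^j=0$ for $0\le2j<p$. In each row, $p^2\gamma_e(1)$ is a $p$-adic unit. Define $\tau$ by the coefficients
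$$\lambda_e=\ell_e\big/\big(p^2\gamma_e(1)\big)\in\mathbb Z_{(p)} .$$

The monomial $\langle x,y\rangle^{2j}\langle z,z\rangle^j$ in the Gram entries occurs in $\Gamma^j$. Distinct monomials are orthogonal for a $U(3)$-invariant inner product on $\operatorname{Sym}(\operatorname{Sym}^2k^3)$. So the $SL_3$-invariant projection of this monomial is a nonzero multiple of $\Gamma^j$.

Lemma 7 and (7) now show that $u=0$ for $n=0,\dots,p$ in turn. By Proposition 5,
$$\tau(a)=0\quad\text{for every }a\in\mathcal D^G\text{ of weight zero and order at most }p+1.\tag{11}$$

Normalize long roots to have norm $2$, and choose such an $a$ with
$$\mathrm{HC}(a)=\sum\frac{\alpha^{p+1}\partial_\beta^{p+1}}{(p+1)!},$$
summed over ordered pairs of long roots with $(\alpha,\beta)=-1$. We show that $\tau(a)$ has $p$-adic valuation $-1$.

**Step 1: only elements of order $p$ matter.** Let $\Phi_p$ be the $p$-th cyclotomic polynomial. By Carter's tables [Ca], an elliptic element of $W$ with an eigenvalue of $p$-power order has characteristic polynomial $\Phi_p^2$. Let $W_p$ be the set of these elements.

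By Lemma 6 and (10), $\tau_e(a)=Q/(\Phi_p^n\Psi)$ for some $n$. Here $Q\in\mathbb Z[q]$, and $\Psi$ is a product of cyclotomic polynomials with $p\nmid\Psi(1)$. Since $\Psi$ is a unit in the local ring $\mathbb Z_{(p)}[q]/(\Phi_p^n)$, we can write
$$\tau_e(a)=Q_1/\Phi_p^n+Q_2/\Psi,\qquad Q_1,Q_2\in\mathbb Z_{(p)}[q],\quad\deg Q_1<\deg\Phi_p^n .$$
The contribution of $W_p$ to (9) vanishes at $q=\infty$. It has poles only at roots of $\Phi_p$, and accounts for all poles there. So it equals $Q_1/\Phi_p^n$. The remaining terms sum to $Q_2/\Psi$, whose value at $q=1$ lies in $\mathbb Z_{(p)}$.

**Step 2: the contribution of $w\in W_p$.** By (10), we need
$$\Theta=p^{-(p+1)}\sum_{\alpha,\beta}m^{p+1},\qquad m=p\,\big(\beta,\ w(1-w)^{-1}\alpha\big).$$
The $w$-orbit of a long root $\alpha$ sums to zero, so it generates a subsystem $A_{p-1}$. Write its roots as $\varepsilon_i-\varepsilon_j$ with $i,j\in\mathbb Z/p$, where $(\varepsilon_i,\varepsilon_j)=\delta_{ij}-1/p$ and $w\varepsilon_i=\varepsilon_{i+1}$.

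For $F_4$, each of the $24$ long roots can be written $\alpha=\varepsilon_0-\varepsilon_1$, and then $w(1-w)^{-1}\alpha=\varepsilon_1$. The long roots outside $A_2$ project to the vectors $\pm\varepsilon_i$, three times each. So $m$ takes the values $0,1,2,3$ with multiplicities $1,3,3,1$. Hence
$$\Theta=24\cdot132/3^4,\qquad v_3(\Theta)=-2 .$$

For $E_8$, either $\alpha=\varepsilon_0-\varepsilon_1$ or $\alpha=\varepsilon_0-\varepsilon_2$. Then $w(1-w)^{-1}\alpha$ is $\varepsilon_1$ or $\varepsilon_1+\varepsilon_2$ respectively. Each case occurs $120$ times, since $\sum_\alpha(\alpha,w\alpha)=60\operatorname{tr}w=-120$. The nonzero projections of the roots outside $A_4$ are $\pm\varepsilon_i$, ten times each, and $\pm(\varepsilon_i+\varepsilon_j)$, five times each. The $56$ roots $\beta$ therefore give these multiplicities.

| $m$ | $-1$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|---|
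| First case | 0 | 3 | 10 | 15 | 15 | 10 | 3 | 0 |
| Second case | 5 | 3 | 10 | 10 | 10 | 10 | 3 | 5 |

Hence
$$\Theta=120\cdot428800/5^6,\qquad v_5(\Theta)=-3 .$$

In both types $\Theta$ is independent of $w\in W_p$. Put $n_e=|W|^{-1}\sum_{w\in W_p}\sigma_e(w)$ and $\rho_e=n_e/(p^2\gamma_e(1))$. Since $\det(1-w)=p^2$ on $W_p$, Steps 1 and 2 give
$$\tau(a)\equiv\Theta\sum_e\ell_e\rho_e/p^2\pmod{\mathbb Z_{(p)}}.\tag{12}$$

**Step 3: computing $\rho_e$.** Apply (9) to the identity operator. It shows that $n_e$ is the value of $[p]^2\gamma_e(q)$ when $q^{1/2}$ is a primitive $p$-th root of unity. There $[pj]/[p]=j$. For $p\nmid j$, the value of $[j]$ is a cyclotomic unit, congruent to $j$ modulo the prime above $p$. Since $n_e$ is rational, the product of these units is $\pm1$. Thus
$$\rho_e=\pm\prod_{p\,\nmid\,s+1}(s+1)\Big/\prod_{p\,\nmid\,s}s,$$
with the sign determined by $\rho_e\equiv1\pmod p$. This gives the last column of the orbit table.

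Since $\sum\ell_e=0$, we may replace $\rho_e/p^2$ by $(\rho_e-1)/p^2$ in (12).

- For $F_4$ these numbers are $7,7,1$ modulo $9$. Their weighted sum is $-6$ modulo $9$, so it has valuation $1$.
- For $E_8$ they are $21,33,-1,64$ modulo $125$. Their weighted sum is $840-4455-96-64=-25\cdot151$ modulo $125$, so it has valuation $2$.

In both types $v_p(\tau(a))=-1$, contradicting (11).

So $\mathrm{res}_3$ is not injective for $G_2$, $F_4$ and $E_8$. Together with §3 and the known cases quoted in §1, this proves Theorem A. ∎

## 6. Proof of Theorem B

We use the following standard facts [J]. Modules with good filtration are $G$-acyclic. They are closed under cokernels of injections and, by Mathieu's theorem, under tensor products. The dimension of the invariants of such a module is determined by its character.

Put $m=\dim\mathfrak g$ and
$$S(V)=\operatorname{Sym}(\mathfrak g^*\otimes V),\qquad \mathcal C(V)=\operatorname{coker}\big(S(V)\otimes\mathfrak g^*\otimes\Lambda^2V\to S(V)\big),$$
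where the map is dual to the bracket. Then $\mathcal C(K^d)=K[\mathfrak C^d]$. Smaller values of $d$ give multigraded direct summands, so in proving (1) we may assume $d\ge m$.

Over $\mathbb Q$, and for $\dim V=m$, extend this presentation to a finite $G\times GL_m$-equivariant graded free resolution $F_\bullet$. Its terms are finite sums of modules
$$S(V)\otimes\nabla(\mu)\otimes S_\lambda V,$$
where $\nabla(\mu)$ is a dual Weyl module and $S_\lambda$ is a Schur functor. By generic freeness, $F_\bullet$ spreads out and remains a resolution over $K$ for large $p$.

Enlarge $p_0$ so that all dominant weights of $\Lambda^\bullet\mathfrak g^*$ lie in the bottom alcove. Then every $\Lambda^i\mathfrak g^*$ has a good filtration. So does every $S_\nu\mathfrak g^*$, because it has a finite left resolution by sums of tensor products of exterior powers [AB].

Now apply the characteristic-free Cauchy and Littlewood–Richardson filtrations [ABW, B]. Each graded piece of $F_i(V)$ has a finite filtration, natural in $V$, with quotients $U\otimes S_\nu V$, where $U$ has a good filtration. None of the conditions on $p$ involves $d$.

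Let $\mathcal Q$ be the tautological rank $m$ quotient of $K^d$ on the Grassmannian. By Kempf vanishing, $S_\nu\mathcal Q$ has no higher cohomology. Its space of sections is $S_\nu K^d$ if $\nu$ has at most $m$ parts, and zero otherwise. Consequently:

- each $F_i(\mathcal Q)$ is acyclic, and its space of sections has a good filtration, with multigraded character independent of $p$;
- the map $F_i(K^d)\to H^0(F_i(\mathcal Q))$ is surjective;
- this map is bijective for $i=0$, since $S_\nu\mathfrak g^*=0$ when $\nu$ has more than $m$ parts.

The first point shows that $H^0(F_\bullet(\mathcal Q))$ is exact in positive degrees. The other two identify its zeroth homology with $\mathcal C(K^d)$. So $K[\mathfrak C^d]$ has a finite left resolution by modules with good filtration whose characters are independent of $p$. This proves (1).

For (2), take also $p_0>|W|$. Then $K[\mathfrak t^d]^W$ has the same Hilbert series as in characteristic zero. By Noether's bound it is generated in degrees at most $|W|$, hence by functions that each involve at most $|W|$ of the $d$ variables.

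Put $d_0=\min(\delta(\mathfrak g),|W|)$. The map $\mathrm{res}_{d_0}$ is surjective in characteristic zero, so it is surjective for large $p$, by lifting finitely many generators. It follows that $\mathrm{res}_d$ is surjective over $K$ for all $d\le\delta(\mathfrak g)$. By (1) it is bijective.

Finally, suppose $\delta=\delta(\mathfrak g)$ is finite. In characteristic zero, $\mathrm{res}_{\delta+1}$ fails to be bijective in some degree. In that one degree, invariants commute with reduction modulo all large primes. So $\mathrm{res}_{\delta+1}$ is not bijective over $K$ for large $p$, and neither is $\mathrm{res}_d$ for any $d>\delta$. ∎
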